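\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,slashed}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{{\bf g}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\nasla}{\slashed{\nabla}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Stability of Minkowski spacetime for $s>2$]{Global Stability of Minkowski Spacetime Just Above the $L^2$-Curvature Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider strongly asymptotically flat vacuum initial data that are close to trivial data in a weighted $H^s\times H^{s-1}$-norm, with $s>2$.
We prove that their development is causally geodesically complete and decays to Minkowski spacetime, and that the curvature flux through every achronal null hypersurface is small.
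Thus an arbitrarily small fraction of a derivative beyond $L^2$-curvature suffices for global stability; earlier theorems require $s\geq3$.
The proof covers spacetime by regions that are cubes in strongly boosted frames.
We find a gauge in which the linearized equations decay exponentially in the number of cubes crossed, and we apply the local theory of Smith and Tataru in each cube.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the global evolution of vacuum spacetimes whose curvature is controlled only slightly better than in $L^2$.
We prove that Minkowski spacetime is nonlinearly stable in this class.

The question arises from the theory of null hypersurfaces.
Klainerman and Rodnianski \cite{KR1} showed that the $L^2$-flux of curvature controls the geometry of a short null hypersurface.
Alexakis and Shao \cite{AS2,AS1} carried this control out to null infinity, and bounded the Bondi energy and the rate of energy loss by a weighted flux.
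These theorems take the infinite null cone and its flux as given.
To produce a spacetime with such cones from general Cauchy data, one appeals to the stability of Minkowski spacetime, which has needed at least one full derivative more than the flux contains.
The local Cauchy theory, in contrast, has reached the level of the flux \cite{KRS}.
Here we close this gap between the local and the global theory, up to an arbitrarily small fraction of a derivative.

\subsection{Main Quantities}\label{s.quantities}

\subsubsection{Norms of the Data}

Let $e$ be the Euclidean metric on $\R^3$, and let $\langle x\rangle=(1+|x|^2)^{1/2}$.
We measure the Cartesian components of a tensor field in the norms
\[
\|a\|_{H^\sigma_\beta}^2=\|a\|^2_{H^\sigma(|x|<2)}+\sum_{j\geq0}2^{2\beta j}\|a(2^j\,\cdot)\|^2_{H^\sigma(1<|x|<4)}.
\]
Roughly, $a\in H^\sigma_\beta$ has $\sigma$ derivatives and decays faster than $|x|^{-\beta}$.

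\subsubsection{The Boosted Frame}

Let $\eta$ be the Minkowski metric on $\mc M=\{t\geq0\}\subset\R^{1+3}$, and let $u=t-r$, $v=t+r$.
Fix a smooth, positive, even, convex function $f$ with $f(z)=|z|$ for $|z|\geq1$.
Put $F(z)=\int_0^z dz'/f(z')$ and
\begin{equation}\label{e.frame}
\ell=\sqrt{f(u)f(v)},\qquad T=\tfrac12\big(F(u)+F(v)\big),\qquad X=f(v)\partial_v+f(u)\partial_u .
\end{equation}
These are smooth on $\mc M$.
The level sets $\Sigma_T$ of $T$ are spacelike, $\Sigma_0=\{t=0\}$, and $U=X/\ell$ is their future unit normal.
In the region $u\geq1$ they are hyperboloids.
All pointwise norms $|\cdot|$ of tensors refer to the Riemannian metric $\eta+2U\otimes U$.
Near the light cone, $U$ is boosted relative to $\partial_t$ by a factor comparable to $\sqrt r$.

\subsubsection{Curvature Flux}

Let $\mc Q$ be the Bel--Robinson tensor of a vacuum metric.
If $\mc N$ is a null hypersurface, with future generator $L$ and associated volume form $dV_L$, we set
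\[
\mc F_\delta(\mc N)=\int_{\mc N}\ell^{1+\delta}\,\mc Q(U,U,U,L)\,dV_L .
\]
This does not depend on the normalization of $L$.

\subsection{The Results}

\subsubsection{Earlier Work}

The stability theorem of Christodoulou and Klainerman \cite{CK} treats data with $g=(1+2M/r)e+o(r^{-3/2})$ and uses four derivatives of the metric.
Bieri \cite{B} weakened the decay and lowered the number of derivatives to three.
Shen \cite{Sh} weakened the decay further.
Other approaches \cite{Fr,KN,LR,HV} use more derivatives.
To our knowledge, every previous proof requires smallness of at least three derivatives of the metric.

Locally in time, the classical threshold is $s>5/2$.
It was lowered to $s>2$ by Klainerman and Rodnianski \cite{KR2} and by Smith and Tataru \cite{ST}.
The endpoint $s=2$ is the bounded $L^2$-curvature theorem of Klainerman, Rodnianski, and Szeftel \cite{KRS}; see also \cite{CG} for null hypersurfaces at this level.
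In wave coordinates the endpoint fails \cite{EL}.

\subsubsection{The Main Theorem}

\begin{theorem}\label{t.main}
Let $s>2$ and $\beta>3/2$.
There is $\varepsilon>0$ with the following property.
Let $(\R^3,g,K)$ be a smooth solution of the vacuum constraint equations, let $M\in\R$, and assume
\begin{equation}\label{e.small}
\Gamma:=|M|+\big\|g-(1+2M\langle x\rangle^{-1})e\big\|_{H^s_\beta}+\|K\|_{H^{s-1}_{\beta+1}}\leq\varepsilon .
\end{equation}
Then the maximal globally hyperbolic development is future and past causally geodesically complete.

Suppose also that $s<5/2$ and $\delta:=\beta-3/2<1/2$.
Then the future of the initial surface can be identified with $\mc M$ in such a way that its metric $\g$ and curvature $R$ satisfy:
\begin{itemize}
\item Decay of the metric:
\begin{equation}\label{e.c1}|\g-\eta|\lesssim\Gamma\ell^{-\delta}.\end{equation}
\item Decay of the curvature: for every $T\geq0$,
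\begin{equation}\label{e.c2}\int_{\Sigma_T}\ell^{1+2\delta}|R|^2\,dV\lesssim\Gamma^2 .\end{equation}
\item Flux bound: for every compact achronal null hypersurface $\mc N\subset\mc M$,
\begin{equation}\label{e.c3}\mc F_\delta(\mc N)\lesssim\Gamma^2 .\end{equation}
\end{itemize}
The constants depend only on $s$ and $\beta$.
\end{theorem}

The norms in \eqref{e.small} increase with $s$ and $\beta$.
We therefore assume from now on that $2<s<5/2$ and $0<\delta<1/2$.

\begin{remark}
Smoothness is a qualitative assumption, and no norm stronger than \eqref{e.small} enters any constant.
For example, take a compactly supported perturbation of $e$ that is small in $H^s$, and make it scalar-flat by a conformal change.
With $K=0$, this gives admissible data whose $H^3$-norm, and even $C^1$-norm, can be arbitrarily large.
\end{remark}

\begin{remark}
The theorem has three limitations.
It does not reach $s=2$.
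Its spatial decay is that of \cite{CK} up to the factor $r^{-\delta}$, and so is stronger than in \cite{B,LR,Sh}.
Finally, the weights in \eqref{e.c3} are weaker than those assumed in \cite{AS1}, and we do not construct the Bondi energy.
\end{remark}

\subsection{Ideas of the Proof}

\subsubsection{Boosted Cubes}

A small local theory cannot simply be iterated on cubes of size $t$, because a thin outgoing wave becomes large when such a cube is rescaled to unit size.
We use instead cubes of size $\ell$ in the rest frame of $U$.
These are the unit cubes of the metric $\ell^{-2}\eta$, which has bounded geometry.
The boost lowers the frequency of an outgoing wave by exactly the amount needed to keep it bounded on the scale of a cube.
Since the Einstein equations are invariant under boosts and dilations, their nonlinearity has the same size in every cube.
This is the only nonlinear structure that we use.

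\subsubsection{The Gauge}

It remains to make the linearized equations decay in the boosted frame.
The standard wave gauge does not do this, because the boost amplifies some components.
We modify the gauge condition, and add a multiple of it to the equations, so that the linearized operator becomes the wave operator of a metric connection $D$ plus a potential.
Inside the light cone, $U$ is $D$-parallel, and decay follows from the spectral gap of hyperbolic space.
Outside, the system is triangular with respect to boost weight.
The decay rate $\beta>3/2$ is what the most amplified component requires.

\subsubsection{Rough Metrics}

The decay estimate is an energy inequality.
It therefore survives perturbations of the metric whose first derivatives are small in $L^1_TL^\infty$, and it extends to fractional Sobolev spaces by interpolation.
The theorem of \cite{ST}, applied in each cube, supplies this $L^1_TL^\infty$-bound.

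Several ingredients have precedents.
The interior estimate is modelled on the stability of the Milne spacetime, due to Andersson and Moncrief \cite{AM}; see also \cite{LM} for hyperboloidal foliations.
Conformally adapted gauges appear in \cite{GX,Ri}, and constraint damping in \cite{GC}.
Hintz and Vasy \cite{HV} and Hintz \cite{H} combine constraint damping and gauge changes with triangular structures at null infinity, at high regularity.
The derivatives adapted to our cubes are essentially the edge derivatives of \cite{H}.
Our exterior multiplier is of the weighted type in \cite{DR}, and the subtraction of a Schwarzschild tail follows \cite{LR}.

\section{Preliminaries}

Throughout, $\nabla$ is the connection of $\eta$, indices are raised with $\eta$, and
\[ Z=\ell\nabla . \]
We write $Z^{\leq j}k$ for any of $k,Zk,\dots,Z^jk$.

\subsection{The Renormalized Setting}\label{s.setting}

Let $p=F(v)$, $q=F(u)$, $y=(p-q)/2$, and $\varrho=r/\ell$.
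Then $X=\partial_T=\partial_p+\partial_q$, and
\begin{equation}\label{e.renorm}
\ell^{-2}\eta=-dT^2+dy^2+\varrho^2d\omega^2 ,
\end{equation}
where $d\omega^2$ is the round metric.
Fix a smooth function $\psi$ with $\psi(z)=0$ for $z\leq0$ and $\psi(z)=\frac12\log z$ for $z\geq1$, and put
\[
\varphi=\psi(u)+\psi(v),\qquad\phi=d\varphi,\qquad\theta=\ell e^{-\varphi}.
\]
We record the following facts.
\begin{itemize}
\item In the \emph{interior} $\{u\geq1\}$, we have $\ell=\sqrt{t^2-r^2}=e^{T-F(1)}$, $\varrho=\sinh y$, and $\theta=1$.
Thus \eqref{e.renorm} is the product metric on $\R\times\mathbb H^3$.
\item In the \emph{exterior} $\{u\leq-1\}$, we have $e^{2T}=v/|u|$, $\varrho=\cosh T$, and $\theta=|u|^{1/2}$.
\item In the \emph{outer region} $\{u\leq3,\ v\geq10\}$, we have $r\simeq v$, $v/f(u)\simeq e^{2T}$, and $\varrho\simeq e^T$.
There $\theta$ depends only on $u$.
\item Everywhere, $\ell\gtrsim e^T$ and $\theta\gtrsim1$.
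\end{itemize}

We call a tensor field $A$ \emph{uniform} if $|Z^jA|$ is bounded for every $j\geq0$.

\begin{lemma}\label{l.uniform}
The fields $U$, $Z\log\ell$, and $Z\varphi$ are uniform.
The metrics induced by $\ell^{-2}\eta$ on the $\Sigma_T$'s have uniformly bounded geometry.
\end{lemma}

\begin{proof}
In the interior, this is clear from the product structure.
In the outer region, $\varrho\gtrsim1$, and all derivatives of positive order of $\log\varrho$, $\log\ell$, and $\varphi$ with respect to $\partial_p=v\partial_v$ and $\partial_q=f(u)\partial_u$ are bounded.
The claims then follow from \eqref{e.renorm}.
These two regions cover the complement of a compact set.
\end{proof}

\subsection{Norms}

Cover each $\Sigma_T$ by balls $Q$ of a fixed small radius in the metric \eqref{e.renorm}, such that the balls $4Q$ have bounded overlap.
On $4Q$, take normal coordinates and an $\eta$-orthonormal frame with $e_0=U$.
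By Lemma \ref{l.uniform}, these and a partition of unity $\chi_Q$ can be chosen with uniform bounds.
We extend the coordinates to nearby times along $X$.

For a covariant tensor field $k$ of rank $n$, we define the weight
\[ w_n=\ell^\delta\theta^{n+1}\gtrsim e^{\delta T} \]
and, using frame components on $\Sigma_T$, the norms
\[
\|k\|_\sigma^2=\sum_Q\|\chi_Qw_nk\|^2_{H^\sigma(\R^3)},\qquad[k]_\sigma=\|k\|_\sigma+\|\nabla_Xk\|_{\sigma-1}.
\]
In $\|Z^jk\|_\sigma$, we keep the weight $w_n$ of $k$.
Note that $\|k\|_0^2\simeq\int w_n^2|k|^2d\nu$, where $d\nu=\varrho^2dy\,d\omega$.
The symbol $\|\cdot\|_\infty$ denotes the \emph{unweighted} supremum on $\Sigma_T$.

These spaces are retracts of $\ell^2(H^\sigma(\R^3))$, so they form a complex interpolation scale, uniformly in $T$.
On $\R^3$, we use that $H^s\subset C^{1/2}$ and that $C^{1/2}$-functions multiply $H^\sigma$ for $0\leq\sigma<1/2$.
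For $0<\sigma<1/2$, we also use the standard estimates
\begin{align}
\label{e.prod}\|b_1\partial_ib_2\|_{H^\sigma}&\lesssim\|b_1\|_{L^\infty}\|b_2\|_{H^{1+\sigma}}+\|b_2\|_{L^\infty}\|b_1\|_{H^{1+\sigma}},\\
\notag\|b_1b_2\|_{H^\sigma}&\lesssim\|b_1\|_{L^\infty}\|b_2\|_{H^\sigma}+\|b_2\|_{L^\infty}\|b_1\|_{H^\sigma},\\
\notag\|b_1b_2\|_{H^\sigma}&\lesssim\|b_1\|_{H^{1+\sigma}}\|b_2\|_{H^{1+\sigma}},
\end{align}
which follow from the paraproduct decomposition.

\subsection{The Connection $D$}

Define a connection $D=\nabla+B$, compatible with $\eta$, by
\begin{equation}\label{e.D}
(B_\lambda\xi)_\mu=\phi_\mu\xi_\lambda-\eta_{\lambda\mu}\phi^\alpha\xi_\alpha .
\end{equation}
Let $\Box_D$ be its wave operator, in which $\nabla$ is used on the index of differentiation.
Since $\nabla\phi$ is symmetric, $\nabla^\lambda B_\lambda=0$, and so
\begin{equation}\label{e.boxD}
\Box_D=\Box+2B^\lambda\nabla_\lambda+B^\lambda B_\lambda .
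\end{equation}
There is a conformal description.
Let $\tilde\eta=e^{-2\varphi}\eta$ and $\tilde k=e^{-n\varphi}k$.
Then
\begin{equation}\label{e.conf}
Dk=e^{n\varphi}\tilde\nabla\tilde k,\qquad\Box_Dk=e^{(n-2)\varphi}\big(\tilde\Box+2\tilde\nabla\varphi\cdot\tilde\nabla\big)\tilde k ,
\end{equation}
where the operations with a tilde are those of $\tilde\eta$.

For a symmetric contravariant tensor field $H$, we set
\[
L_Hk=\ell^2\big(\Box_Dk+H^{\alpha\beta}D_\alpha D_\beta k\big),\qquad k'=e^\varphi Dk .
\]
The field $k'$ has rank $n+1$, and $w_{n+1}k'=w_n\ell Dk$.
Under \eqref{e.conf}, it corresponds to $\tilde\nabla\tilde k$.
The commutator of $\tilde\nabla$ with $\tilde\Box+2\tilde\nabla\varphi\cdot\tilde\nabla$ is of \emph{first} order, and its coefficients are polynomials in the derivatives of $\varphi$.
By Lemma \ref{l.uniform}, it follows that
\begin{equation}\label{e.comm}
\theta\,L_H(k')=\ell D(L_Hk)+A\,L_Hk+A\,Z^{\leq1}k+A\,Z^{\leq1}H\cdot Z^{\leq2}k .
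\end{equation}
Here and below, each term with a factor $A$ stands for a finite sum of contractions with uniform fields.

\subsection{The Reduced Equations}

For $|M|$ small and $r\geq1$, define $R_M(r)$ by $r=R_M+2M\log(R_M-2M)$.
The Schwarzschild metric is
\[ \g_{\rm S}=(1-2M/R_M)(-dt^2+dr^2)+R_M^2\,d\omega^2 . \]
Fix a smooth $\chi_0$ that equals $1$ on $(-\infty,-2]$ and $0$ on $[-1,\infty)$.
Our background is
\[ \g_b=\eta+h_b,\qquad h_b=\chi_0(u)(\g_{\rm S}-\eta). \]
The tensor $h_b$ is a combination of $du\,dv$ and $r^2d\omega^2$, both of which are unaffected by radial boosts.
Since $R_M=r+O(|M|\log(2+r))$, with corresponding bounds for derivatives,
\begin{equation}\label{e.hb}
|Z^jh_b|\lesssim_j|M|v^{-1}\log(2+v)\lesssim|M|e^{-T}.
\end{equation}

Write $\g=\g_b+h$ and $\bar h=h-\frac12(\tr_\eta h)\eta$.
Let $\mc C$ be the Christoffel symbols of $\g$ minus those of $\g_b$.
Our gauge condition is $\Upsilon=0$, where
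\[
\Upsilon_\nu=\g_{\nu\lambda}\,(\g^{-1})^{\alpha\beta}\,\mc C^\lambda_{\alpha\beta}-2\phi^\alpha\bar h_{\alpha\nu}.
\]
The reduced equations are
\begin{equation}\label{e.red}
\Ric(\g)_{\mu\nu}=\nabla^{\g}_{(\mu}\Upsilon_{\nu)}+2\phi_{(\mu}\Upsilon_{\nu)} .
\end{equation}
Suppose a smooth solution has $\Upsilon=0$ on $\Sigma_0$ and satisfies the constraints there.
The constraints then force $\nabla\Upsilon=0$ on $\Sigma_0$, and the Bianchi identity gives a homogeneous linear wave equation for $\Upsilon$.
Hence $\Upsilon\equiv0$ and $\Ric(\g)=0$, as in the usual wave gauge.

We write $a$ for any smooth function of $(x,h)$, defined for small $|h|$, that is bounded with all its derivatives in the charts and frames above.

\begin{lemma}\label{l.structure}
With $H=\g^{-1}-\eta^{-1}$, equation \eqref{e.red} has the form
\begin{equation}\label{e.main}
L_Hh+\ell^2Vh=\mc N_h+\mc S ,
\end{equation}
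where:
\begin{itemize}
\item $Vh$ is a sum of contractions of $h$ with $\phi\otimes\phi$ and $\nabla\phi$.
In the interior, $-\ell^2V$ multiplies $h_{00}$ by $4$, $h_{0i}$ by $2$, the trace part of $h_{ij}$ by $4$, and the traceless part of $h_{ij}$ by $-2$.
\item $\mc N_h$ is a finite sum of terms $a\,Z^{\leq1}h\cdot Z^{\leq1}h$ and $a\,Z^{\leq2}h_b\cdot Z^{\leq1}h$.
\item $\mc S=2\ell^2\Ric(\g_b)$ is supported in $\{-2\leq u\leq-1\}$, and
\begin{equation}\label{e.S}
|Z^j\mc S|\lesssim_j|M|(1+T)e^{-2T},\qquad\|Z^{\leq1}\mc S\|_1\lesssim|M|e^{-T/2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
See Appendix \ref{a.structure}.
\end{proof}

\begin{lemma}\label{l.data}
Assume \eqref{e.small}.
There are smooth Cauchy data for \eqref{e.red} on $\Sigma_0$ that induce $(g,K)$ up to a diffeomorphism, satisfy $\Upsilon=0$, and obey $[h(0)]_s\lesssim\Gamma$.
\end{lemma}

\begin{proof}
See Appendix \ref{a.data}.
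\end{proof}

\subsection{Strategy of the Proof}

The proof has two components.
The first is a decay estimate for linear equations on a rough metric.

\begin{lemma}\label{l.decay}
Fix a rank $n$.
There are $\varepsilon_0,c,C>0$ such that the following holds for every $T_*$.
Let $H$ be smooth for $0\leq T\leq T_*$, with
\begin{equation}\label{e.Hass}
\|H\|_\infty\leq\varepsilon_0,\qquad\int_0^{T_*}\lambda\,dT\leq1,\qquad\lambda:=\|H\|_\infty+\|ZH\|_\infty .
\end{equation}
If $L_Hk=0$, $0\leq\sigma\leq1$, and $0\leq T_1\leq T\leq T_*$, then
\begin{equation}\label{e.decay}
[k(T)]_{1+\sigma}\leq Ce^{-c(T-T_1)}[k(T_1)]_{1+\sigma}.
\end{equation}
For $\sigma=0$, the same holds for symmetric $2$-tensors solving $L_Hk+\ell^2Vk=0$.
\end{lemma}

The second is a local estimate for the nonlinear equations.
Define
\[ \mu(T)=\|h\|_\infty+\|Zh\|_\infty+|M|e^{-T}. \]

\begin{lemma}\label{l.local}
There are $\varepsilon_*,c_0,C>0$ such that the following holds for every $T_1\geq0$.
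Given smooth Cauchy data on $\Sigma_{T_1}$ with $\Gamma_1:=[h(T_1)]_s+|M|\leq\varepsilon_*$, equation \eqref{e.main} has a unique smooth solution for $T\in I=[T_1,T_1+c_0]$, and
\[
\sup_I\,[h]_s+e^{\delta T_1}\|\mu\|_{L^2(I)}\leq C\,\Gamma_1 .
\]
\end{lemma}

We prove these lemmas in Sections \ref{s.linear} and \ref{s.local}, and combine them in Section \ref{s.global}.

\section{Linear Decay Estimates}\label{s.linear}

In this section, $\mc P$ denotes either $\ell^2\Box_D$ on tensors of rank $n$, or $\ell^2(\Box_D+V)$ on symmetric $2$-tensors.
We write $w=w_n$, and $\langle\cdot,\cdot\rangle$ for the positive inner product on tensors.
All fields $k$ are smooth, with compact support on each $\Sigma_T$.

\begin{proposition}\label{p.energy}
There are $T_0,c>0$, a quadratic form $E\simeq[k]_1^2$, and uniform fields $A_0,A_1$, with $A_1$ self-adjoint, such that for every $k$ and every $T\geq T_0$,
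\begin{equation}\label{e.energy}
\frac{dE}{dT}\leq-2cE-2\int_{\Sigma_T}w^2\big\langle\mc Pk,\,A_1D_Xk+A_0k\big\rangle\,d\nu .
\end{equation}
\end{proposition}

We construct $E$ from an outer and an inner part.
We take $T_0$ so large that $\{u\leq3,\ T\geq T_0\}$ lies in the outer region.

\subsection{The Equations in the Outer Region}

Let
\[ e_+=\ell^{-1}v\,\partial_v,\qquad e_-=\ell^{-1}f(u)\,\partial_u, \]
so that $U=e_++e_-$.
Let $e_A$, $A=1,2$, be orthonormal and tangent to the spheres, and parallel along $\partial_u$ and $\partial_v$.
We have $\phi=dv/(2v)+\psi'(u)\,du$.
A direct computation from \eqref{e.D} shows that $D_{\partial_u}$ and $D_{\partial_v}$ annihilate $\theta e_+$, $\theta^{-1}e_-$, and $e_A$, and that
\begin{equation}\label{e.cpm}
\ell D_{e_A}e_\pm=c_\pm e_A,\qquad c_+=\frac{v}{2r}-\frac12,\qquad c_-=-f(u)\Big(\frac1{2r}+\psi'(u)\Big).
\end{equation}
Both $c_\pm$ are bounded, and $|c_-|\lesssim e^{-2T}$ when $u\leq-1$.

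The \emph{boost weight} of a component of $k$ is the number of its arguments equal to $e_+$ minus the number equal to $e_-$.
Let $k_j$, $-n\leq j\leq n$, be the part of $k$ of boost weight $j$.
We regard $k_j$ as a collection of tensors on the unit sphere, whose connection and Laplacian we denote by $\nasla$ and $\slashed\Delta$.
By \eqref{e.cpm} and the compatibility of $D$ with $\eta$,
\[
\ell D_{e_A}=\varrho^{-1}\nasla_A+c_+N^+_A+c_-N^-_A ,
\]
where the $N^\pm$ are algebraic and $\nasla$-parallel, and $(N^\pm k)_j$ depends only on $k_{j\mp1}$.

The potential has a similar structure.
For $u\leq-1$, we have
\[
\ell^2\phi\otimes\phi=\frac{\ell^2}{4v^2}\,dv^2,\qquad\ell^2\nabla\phi=-\frac{\ell^2}{2v^2}\,dv^2+O(e^{-2T}).
\]
The tensor $\ell^2v^{-2}dv^2$ is bounded and has boost weight $2$.
Boost weights add under contraction, so $(\ell^2Vk)_j=O(|k_{j-2}|)+O(e^{-2T}|k|)$ there.

Now set
\[ \Psi_j=r\,\theta^jk_j . \]
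The factor $\theta^j$ converts $k_j$ to components in the radially parallel frame.
The radial part of $\Box_D$ acts on these as it does on scalars.
Therefore
\begin{equation}\label{e.Psi}
\big(\partial_T^2-\partial_y^2-\varrho^{-2}\slashed\Delta\big)\Psi_j=r\theta^j\big(\mc R_j-(\mc Pk)_j\big),
\end{equation}
where, with $\mc D_i=|\varrho^{-1}\nasla k_i|+|k_i|$,
\begin{equation}\label{e.R}
|\mc R_j|\lesssim\sum_{i<j}\mc D_i+\big(e^{-2T}+1_{\{u\geq-1\}}\big)\sum_i\mc D_i .
\end{equation}
It is important that $\mc R_j$ contains no $T$- or $y$-derivatives.

\subsection{The Outer Energy}

Let $\Lambda$ be a large constant.
Choose a smooth nonincreasing function $\chi(u)$ that equals $1$ for $u\leq-2$, is positive for $u<3$, vanishes for $u\geq3$, and satisfies $f\chi'\leq-\Lambda\chi$ on $[-1,3]$.
Define
\[ m_j=\chi\,w^2\ell^{-2}\theta^{-2j}. \]
For $u\leq-1$, this equals $\chi\,v^{\delta-1}|u|^{\delta+n-j}$, and $\partial_T\varrho\geq0$.
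For $-1\leq u\leq3$, it equals $\chi v^{\delta-1}$ times a fixed positive function of $u$, and $\partial_T\log\varrho$ is bounded.
Recall that $j\leq n$ and $\delta<1/2$.
With $C$ independent of $\Lambda$, and $\Lambda'=(\Lambda-C)1_{\{u\geq-1\}}$, we obtain
\begin{equation}\label{e.m}
\begin{gathered}
\partial_pm_j\leq-\delta m_j,\qquad\partial_qm_j\leq-(\delta+\Lambda')m_j,\\
\partial_T(m_j\varrho^{-2})\leq-(2\delta+\Lambda')m_j\varrho^{-2}.
\end{gathered}
\end{equation}

Put
\[
d_j=m_j\big(\varrho^{-2}|\nasla\Psi_j|^2+\delta^2|\Psi_j|^2\big),\qquad E_j=\int\big(m_j|\partial_T\Psi_j|^2+m_j|\partial_y\Psi_j|^2+d_j\big)\,dy\,d\omega .
\]
Note that $|\partial_T\Psi|^2+|\partial_y\Psi|^2=2|\partial_p\Psi|^2+2|\partial_q\Psi|^2$.
Integrating by parts in $y$ and $\omega$, and using \eqref{e.Psi}, we find
\begin{align*}
\frac{dE_j}{dT}=\int\Big(&4\,\partial_qm_j|\partial_p\Psi_j|^2+4\,\partial_pm_j|\partial_q\Psi_j|^2+\partial_T(m_j\varrho^{-2})|\nasla\Psi_j|^2\\
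&+\delta^2\partial_Tm_j|\Psi_j|^2+2\delta^2m_j\langle\Psi_j,\partial_T\Psi_j\rangle\\
&+2m_jr\theta^j\big\langle\partial_T\Psi_j,\ \mc R_j-(\mc Pk)_j\big\rangle\Big)\,dy\,d\omega .
\end{align*}
By \eqref{e.m}, the first four terms contribute at most $-2\delta E_j-\int\Lambda'd_j$.
The fifth contributes at most $\delta E_j$.
Since $m_jr^2\theta^{2j}=\chi w^2\varrho^2$ does not depend on $j$, estimate \eqref{e.R} gives
\[
m_jr^2\theta^{2j}|\mc R_j|^2\lesssim\sum_{i<j}d_i+\big(e^{-4T}+1_{\{u\geq-1\}}\big)\sum_id_i .
\]
Let $J_j=2\int m_jr\theta^j\langle\partial_T\Psi_j,(\mc Pk)_j\rangle\,dy\,d\omega$.
By the Cauchy--Schwarz inequality,
\begin{align*}
\frac{dE_j}{dT}\leq{}&-\frac\delta2E_j+C\sum_{i<j}E_i+Ce^{-4T}\sum_iE_i\\
&+\int_{\{u\geq-1\}}\Big(C\sum_id_i-(\Lambda-C)d_j\Big)\,dy\,d\omega-J_j ,
\end{align*}
with $C$ independent of $\Lambda$ and $T_0$.

Define $E_{\rm out}=\sum_j\kappa^jE_j$.
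First choose $\kappa>0$ small, so that the terms with $i<j$ are absorbed.
Then choose $\Lambda$ large, so that the integrals over $\{u\geq-1\}$ have a nonpositive sum.
Finally, increase $T_0$.
This yields
\begin{equation}\label{e.out}
\frac{dE_{\rm out}}{dT}\leq-\frac\delta4E_{\rm out}-\sum_j\kappa^jJ_j,\qquad E_{\rm out}\simeq\int\chi\,w^2\big(|Zk|^2+|k|^2\big)\,d\nu .
\end{equation}

\subsection{The Inner Energy}

In the interior, $\tilde\eta$ is the product metric on $\R\times\mathbb H^3$, and $\varphi=T-F(1)$.
We identify $k$ with $\tilde k$.
By \eqref{e.conf},
\[
-\mc Pk=\partial_T^2k+2\partial_Tk+\mc Lk ,
\]
where $\mc L=-\Delta_{\mathbb H^3}$ or $\mc L=-\Delta_{\mathbb H^3}-\ell^2V$.

In both cases, $\mc L\geq1$ on $L^2(\mathbb H^3)$.
Indeed, $-\Delta\geq1$ on functions, and hence on all tensors by Kato's inequality.
By Lemma \ref{l.structure}, the potential is negative only on traceless symmetric spatial tensors $z$, where it equals $-2$.
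For these, the Bochner formula on $\mathbb H^3$ gives
\[
\int|\nabla z|^2-3|z|^2=\int\tfrac12|\nabla_iz_{jl}-\nabla_jz_{il}|^2+|\dv z|^2\geq0 .
\]

Let $\zeta(u)$ be smooth, equal to $0$ for $u\leq1$ and to $1$ for $u\geq2$.
Put $z=\zeta k$, regarded as a compactly supported field on $\mathbb H^3$, and let $G=\partial_T^2z+2\partial_Tz+\mc Lz$.
With norms and inner products in $L^2(\mathbb H^3)$, define
\[
E_{\rm in}=e^{2\delta T}\Big(\|\partial_Tz+z\|^2+\big\langle(\mc L-\tfrac34)z,z\big\rangle\Big).
\]
This is comparable to $\int w^2(|Zz|^2+|z|^2)\,d\nu$.
The field $\hat z=e^Tz$ solves $\partial_T^2\hat z+(\mc L-1)\hat z=e^TG$.
Hence the quantity
\[ \hat E=\|\partial_T\hat z\|^2+\langle(\mc L-1)\hat z,\hat z\rangle+\tfrac14\|\hat z\|^2=e^{(2-2\delta)T}E_{\rm in} \]
satisfies $d\hat E/dT\leq\frac12\hat E+2e^T\langle\partial_T\hat z,G\rangle$.
As $\delta<1/2$, we get
\[
\frac{dE_{\rm in}}{dT}\leq-\tfrac12E_{\rm in}+2e^{2\delta T}\langle\partial_Tz+z,G\rangle .
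\]
Now $G+\zeta\mc Pk$ is supported in $\{1\leq u\leq2\}$ and is bounded by $C(|Zk|+|k|)$.
On this set $\chi\gtrsim1$, so
\begin{equation}\label{e.in}
\frac{dE_{\rm in}}{dT}\leq-\tfrac14E_{\rm in}+CE_{\rm out}-2e^{2\delta T}\langle\partial_Tz+z,\zeta\mc Pk\rangle .
\end{equation}

Let $E=E_{\rm out}+\kappa'E_{\rm in}$, with $\kappa'>0$ small.
Then $E\simeq[k]_1^2$, and \eqref{e.out} and \eqref{e.in} give \eqref{e.energy}.
The field $A_1$ is $\chi\sum_j\kappa^j\Pi_j$ plus a constant multiple of $\zeta^2$, where $\Pi_j$ is the orthogonal projection onto boost weight $j$.
It is uniform and self-adjoint, and $A_0$ is uniform as well.
This proves Proposition \ref{p.energy}.

\subsection{Proof of Lemma \ref{l.decay}}

By density and finite speed of propagation, we may assume that the data are smooth and compactly supported.

\subsubsection{The Case $\sigma=0$}

The equation reads $\mc Pk=-\ell^2H^{\alpha\beta}D_\alpha D_\beta k$.
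We substitute this into \eqref{e.energy}.
In a chart, the symmetry of $H$ and $A_1$ gives
\begin{align*}
2\langle H^{\alpha\beta}\partial_\alpha\partial_\beta k,A_1\partial_Tk\rangle={}&2\partial_\alpha\langle H^{\alpha\beta}\partial_\beta k,A_1\partial_Tk\rangle-\partial_T\langle H^{\alpha\beta}\partial_\alpha k,A_1\partial_\beta k\rangle\\
&+O\big(\lambda|Z^{\leq1}k|^2\big).
\end{align*}
The term with $A_0$ needs just one integration by parts.
Derivatives of $w$, of the frame, and of the volume form produce errors of the same size.
Thus there is a quadratic form $E_H$, with $|E_H|\lesssim\|H\|_\infty E$, such that
\[
\frac d{dT}(E+E_H)\leq-2cE+C\lambda E,\qquad T\geq T_0 .
\]
For small $\varepsilon_0$, we have $E+E_H\simeq E$, and Gr\"onwall's inequality gives \eqref{e.decay} for $T_1\geq T_0$.
On the fixed interval $[0,T_0]$, the standard energy estimate with multiplier $w^2D_Xk$ bounds the growth of $[k]_1$ by a constant.
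This settles $\sigma=0$, in every rank, with or without $V$.

\subsubsection{The Case $0<\sigma\leq1$}

Let $L_Hk=0$.
The equation expresses $\nabla_X^2k$ through derivatives containing at most one factor $\nabla_X$, so $[k]_2\simeq[k]_1+[k']_1$.
By \eqref{e.comm},
\[ \|L_H(k')\|_0\lesssim[k]_1+\lambda[k']_1 . \]
Apply the case $\sigma=0$ to $k$ and, through Duhamel's formula, to $k'$.
This gives
\[
[k'(T)]_1\lesssim(1+T-T_1)e^{-c(T-T_1)}[k(T_1)]_2+\int_{T_1}^Te^{-c(T-\tau)}\lambda\,[k']_1\,d\tau .
\]
Gr\"onwall's inequality and \eqref{e.Hass} now yield \eqref{e.decay} for $\sigma=1$, with a smaller $c$.
The solution operator from $\Sigma_{T_1}$ to $\Sigma_T$ is linear, so the intermediate values of $\sigma$ follow by interpolation.
This completes the proof of Lemma \ref{l.decay}.

\section{Local Estimates}\label{s.local}

We use the main theorem of \cite{ST}, in its usual form for systems with scalar principal part.

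\begin{theorem}[Smith--Tataru]\label{t.ST}
Let $s>2$, and consider on $\R^{1+3}$ the system
\[ G^{\alpha\beta}(W)\,\partial_\alpha\partial_\beta W=q^{\alpha\beta}(W)(\partial_\alpha W,\partial_\beta W) \]
for a vector-valued function $W$.
Assume that $G$ is Lorentzian with $G^{00}=-1$, and that $G$, $G^{-1}$, and $q$ are smooth and bounded with all derivatives.
For each $R>0$, there are $c,C>0$ such that smooth compactly supported data of $H^s\times H^{s-1}$-norm at most $R$ generate a smooth solution for $0\leq x^0\leq c$, with
\[ \|\partial W\|_{L^\infty H^{s-1}}+\|\partial W\|_{L^2L^\infty}\leq C . \]
\end{theorem}

We apply this on a bounded domain of dependence, where two extensions are immediate.

First, the coefficients may depend on $x$, and the right-hand side may be any polynomial of degree at most two in $\partial W$.
To see this, adjoin unknowns $Y^\mu$ that solve $G^{\alpha\beta}\partial_\alpha\partial_\beta Y^\mu=0$, with cut-off versions of the data of $x^\mu$.
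Replace $x$ by $Y$ in the coefficients, and multiply the terms of lower degree by powers of $\partial_0Y^0$.
By finite speed of propagation, $Y=x$ on the domain in question.

Second, $c$ and $C$ are uniform over any uniformly hyperbolic family of coefficients that is bounded in $C^\infty$ on a fixed compact set of values of $(x,W)$ and is fixed outside it.
Otherwise, uniformity would fail along a sequence of coefficients.
A rapidly convergent subsequence lies on a single smooth one-parameter family.
Adjoining the parameter as one more unknown, constant on the domain, would contradict Theorem \ref{t.ST}.

\subsection{Proof of Lemma \ref{l.local}}

Fix a ball $Q\subset\Sigma_{T_1}$.
Let $\varepsilon_Q$ be the unweighted $H^s\times H^{s-1}$-norm of the Cauchy data of $h$ on $4Q$.
If the chart over $4Q$ meets the support of $\mc S$ during $[T_1,T_1+1]$, we add $|M|(1+T_1)e^{-2T_1}$ to $\varepsilon_Q$.
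There are $O(e^{2T_1})$ balls of this kind, and on them $w_2\simeq e^{\delta T_1}$.
Hence
\begin{equation}\label{e.sum}
\sum_Qw_2(Q)^2\varepsilon_Q^2\lesssim\Gamma_1^2 ,
\end{equation}
where $w_2(Q)$ is the value at the center of $Q$.

If $\varepsilon_Q=0$, we take $h=0$ near $Q$.
Otherwise, put $W=h/\varepsilon_Q$, and divide \eqref{e.main} by $\varepsilon_Q$ and by minus the coefficient of $\partial_T^2h$.
By Lemmas \ref{l.uniform} and \ref{l.structure}, $W$ solves a system of the type just discussed.
Its coefficients, including the source $\mc S/\varepsilon_Q$, are bounded in $C^\infty$ independently of $Q$, $T_1$, and the data.
Cut off the data outside $3Q$.
They then have bounded norm, and satisfy $|W|\leq C_1$ for a fixed $C_1$.
Cut off the coefficients outside $4Q$ and for $|W|\geq2C_1$.

Theorem \ref{t.ST} gives a solution for a uniform time $c_0$.
After decreasing $c_0$, the bound on $\partial W$ in $L^2L^\infty$ ensures that $|W|<2C_1$, and the cutoffs do not influence $I\times2Q$.
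On this set, therefore,
\[
\|h\|_{L^\infty H^s}+\|\partial_Th\|_{L^\infty H^{s-1}}+\|h\|_{L^\infty L^\infty}+\|Zh\|_{L^2L^\infty}\lesssim\varepsilon_Q .
\]
The local solutions agree on overlaps, by uniqueness for smooth solutions.
The bound for $[h]_s$ follows from \eqref{e.sum}.
Finally, we bound the supremum over $Q$ by a sum:
\[
\int_I\big(\|h\|_\infty^2+\|Zh\|_\infty^2\big)\,dT\lesssim\sum_Q\varepsilon_Q^2\lesssim e^{-2\delta T_1}\Gamma_1^2 .
\]
This proves Lemma \ref{l.local}.

\section{Proof of the Main Theorem}\label{s.global}

We solve \eqref{e.main} with the data from Lemma \ref{l.data}.
Let $\sigma=s-2\in(0,1/2)$.

\subsection{Global Existence}

Fix a small $\varepsilon_1>0$, and assume that $\Gamma$ is much smaller than $\varepsilon_1$.
Suppose that the solution exists on $[0,T_*]$, for some $T_*\geq0$, with $[h]_s\leq\varepsilon_1$.
We apply Lemma \ref{l.local} on consecutive intervals and sum the resulting geometric series.
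The solution extends to $[0,T_*+c_0]$, where
\begin{equation}\label{e.boot}
[h]_s\lesssim\varepsilon_1,\qquad\int_0^{T_*+c_0}(\mu+\mu^2)\,dT\lesssim\varepsilon_1 .
\end{equation}
We claim that $[h]_s\lesssim\Gamma$ on this interval, with a constant independent of $T_*$.
By induction, this gives a global solution.

By \eqref{e.hb} and \eqref{e.boot}, the tensor $H=\g^{-1}-\eta^{-1}$ satisfies \eqref{e.Hass}.
Moreover, all coefficients $a$ are uniformly bounded in $C^{1/2}$ in each chart, so they act boundedly on the norm $\|\cdot\|_\sigma$.
Define
\[ h'=e^\varphi Dh,\qquad\mc X=[h]_1+[h']_{1+\sigma}. \]
This controls $\|Z^jh\|_{s-j}$ for $j\leq2$.
Solving \eqref{e.main} for the second time derivative gives
\begin{equation}\label{e.tt}
\nabla_X^2h=a\,Z_\top Zh+a\,Z^{\leq1}h+a\,Zh\cdot Zh+a\,\mc S ,
\end{equation}
where $Z_\top$ is a component of $Z$ tangent to $\Sigma_T$.
Together with \eqref{e.prod}, this shows that
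\[ [h]_s\lesssim\mc X\lesssim[h]_s+|M| . \]
In particular, $\mc X$ is bounded on the interval, and $\mc X(0)\lesssim\Gamma$.

\subsubsection{The Lower-Order Estimate}

Lemma \ref{l.structure} gives
\[ \|\mc N_h+\mc S\|_0\lesssim\mu\mc X+|M|e^{-T/2}. \]
We use the last statement of Lemma \ref{l.decay} and Duhamel's formula.
With \eqref{e.boot}, this yields
\begin{equation}\label{e.low}
\sup\,[h]_1\lesssim\Gamma+\varepsilon_1\sup\mc X .
\end{equation}

\subsubsection{The Top-Order Estimate}

Insert $L_Hh=-\ell^2Vh+\mc N_h+\mc S$ into \eqref{e.comm}.
We see that $\theta L_H(h')$ is a finite sum of terms of the forms
\[
A\,Z^{\leq1}h,\qquad A\,Z^{\leq1}\mc S,\qquad a\,Y\cdot Z^{\leq2}h,\qquad a\,Y\cdot Y\cdot Z^{\leq1}h ,
\]
where each $Y$ is either $Z^{\leq1}h$ or $Z^{\leq3}h_b$.
In the third type, we eliminate $\nabla_X^2h$ by \eqref{e.tt}, so that every remaining second derivative has a tangential factor.

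We now estimate each term in each chart, and take the weighted square sum.
The factors $Z^{\leq3}h_b$ are bounded in $C^1$ by $C|M|e^{-T}$, and so is $\mc S$ when it multiplies $Z^{\leq1}h$.
Terms containing only $\mc S$ and $h_b$ are handled by \eqref{e.S}.
The terms $Z^{\leq1}h\cdot Z_\top Zh$ are handled by the first estimate in \eqref{e.prod}, and the other products by the second.
We obtain
\[
\|L_H(h')\|_\sigma\lesssim\|Z^{\leq1}h\|_\sigma+(\mu+\mu^2)\mc X+|M|e^{-T/2}.
\]
Apply Lemma \ref{l.decay} in rank three.
In Duhamel's formula, the source is divided by the coefficient of $\partial_T^2$, which is one of the multipliers $a$.
Since the kernel $e^{-c(T-\tau)}$ is integrable,
\begin{equation}\label{e.top}
\sup\,[h']_{1+\sigma}\lesssim\Gamma+\sup\|Z^{\leq1}h\|_\sigma+\varepsilon_1\sup\mc X .
\end{equation}
By interpolation, $\|Z^{\leq1}h\|_\sigma\leq\kappa\mc X+C_\kappa[h]_1$ for every $\kappa>0$.
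We combine \eqref{e.low} and \eqref{e.top}, choosing first $\kappa$ and then $\varepsilon_1$ small.
This gives $\sup\mc X\lesssim\Gamma$, which proves the claim.

The solution is thus global, and one more application of Lemma \ref{l.local} gives
\begin{equation}\label{e.final}
\sup_{T\geq0}\mc X\lesssim\Gamma,\qquad\int_0^\infty\mu\,dT\lesssim\Gamma .
\end{equation}
Because $|\g-\eta|$ is small, $T$ is a time function for $\g$, and $|dy/dT|\leq2$ along causal curves.
Hence each $\Sigma_T$ is a Cauchy surface.
By Lemma \ref{l.data}, $\Upsilon\equiv0$, and $\g$ is a vacuum development of $(g,K)$.

\subsection{Completeness}

A direct computation gives
\[
\mc L_X\eta=\big(f'(u)+f'(v)\big)\eta+b\,r^2d\omega^2,\qquad b=2\,\frac{f(v)-f(u)}{v-u}-f'(u)-f'(v).
\]
We have $b=0$ in the interior and $b\geq0$ in the exterior.
For $|u|\leq1$ and large $v$, we have $b=1-f'(u)+O(v^{-1})$, and $f'\leq1$.
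Thus $b\geq-Ce^{-2T}$ everywhere.
Also, $|\mc L_X(\g-\eta)|\lesssim\mu$.

Let $\gamma(\tau)$ be a future-directed causal geodesic in $\mc M$, with $\g(\dot\gamma,\dot\gamma)\in\{0,-1\}$.
Put $\mc E=-\g(\dot\gamma,X)$.
Then $\mc E\simeq\ell|\dot\gamma|$ and $\dot T\simeq|\dot\gamma|/\ell$, so that $|\dot\gamma|^2\simeq\mc E\dot T$.
Therefore
\[
\dot{\mc E}=-\tfrac12(\mc L_X\g)(\dot\gamma,\dot\gamma)\leq C+C\big(\mu+e^{-2T}\big)\mc E\,\dot T .
\]
By \eqref{e.final} and Gr\"onwall's inequality, $\mc E(\tau)\lesssim\mc E(0)+\tau$.
Since $\dot T\simeq\mc E/\ell^2\lesssim\mc E$, the function $T$ is bounded on bounded intervals of $\tau$.
On such an interval, $(\gamma,\dot\gamma)$ stays in a compact set.
Hence $\gamma$ is future complete.

In the maximal development, every point to the future of $\Sigma_0$ lies on a timelike geodesic issuing from $\Sigma_0$.
So $\mc M$ is the entire future of $\Sigma_0$.
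The past is treated by replacing $K$ with $-K$.

\subsection{Decay and Curvature Flux}

Estimate \eqref{e.c1} follows from \eqref{e.final}, the Sobolev embedding, and \eqref{e.hb}, since $\ell\leq v$ on the support of $h_b$.

Next, $\ell^2R$ is a sum of terms $a\,Z^{\leq2}(h+h_b)$ and $a\,Z(h+h_b)\cdot Z(h+h_b)$.
In the exterior, $v=|u|e^{2T}$, $\ell=|u|e^T$, and $d\nu\simeq e^{2T}|u|^{-1}d|u|\,d\omega$.
Hence \eqref{e.hb} gives $\int\ell^{2\delta}|Z^{\leq2}h_b|^2d\nu\lesssim M^2$.
Together with \eqref{e.final} and the embedding $H^1\subset L^4$ in each chart, this gives
\[ \int_{\Sigma_T}\ell^{2\delta}|\ell^2R|^2\,d\nu\lesssim\Gamma^2 . \]
As $dV\simeq\ell^3d\nu$, this is \eqref{e.c2}.

Finally, let $\mc J=\ell^{1+\delta}\mc Q(U,U,U,\cdot)$.
Since $\mc Q$ is divergence-free,
\[ |\dv_{\g}\mc J|\lesssim(1+\mu)\,\ell^\delta|R|^2 . \]
The spacetime volume form is comparable to $\ell\,dT\,dV$, and $\ell^{-\delta}\lesssim e^{-\delta T}$.
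By \eqref{e.c2} and \eqref{e.final}, the integral of $|\dv_\g\mc J|$ over $\mc M$ is $O(\Gamma^2)$.
So is the flux of $\mc J$ through $\Sigma_0$.
Apply the divergence theorem on the compact set $J^-(\mc N)\cap\mc M$.
Its future boundary is an achronal Lipschitz hypersurface containing $\mc N$, and the flux through every part of it is nonnegative.
This proves \eqref{e.c3}, and completes the proof of Theorem \ref{t.main}.

\appendix

\section{Proof of Lemma \ref{l.structure}}\label{a.structure}

\subsection{The Linear Part}

Take $M=0$, and linearize at $h=0$.
The linearizations of $\Ric$ and $\Upsilon$ are
\[
-\tfrac12\Box h_{\mu\nu}+\nabla_{(\mu}(\dv\bar h)_{\nu)},\qquad(\dv\bar h)_\nu-2\phi^\alpha\bar h_{\alpha\nu}.
\]
Hence $-2$ times the linearization of the difference of the two sides of \eqref{e.red} is
\[
\Box h_{\mu\nu}-4\nabla_{(\mu}\big(\phi^\alpha\bar h_{\nu)\alpha}\big)+4\phi_{(\mu}(\dv\bar h)_{\nu)}-8\phi_{(\mu}\phi^\alpha\bar h_{\nu)\alpha}.
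\]
The terms containing $\nabla\tr h$ cancel.
The remaining first-order terms are
\[
4\phi_{(\mu}\nabla^\lambda h_{\nu)\lambda}-4\phi^\alpha\nabla_{(\mu}h_{\nu)\alpha}=2(B^\lambda\nabla_\lambda h)_{\mu\nu}.
\]
By \eqref{e.boxD}, the linearized operator is $\Box_D+V$, where
\[
(Vh)_{\mu\nu}=-4\bar h_{\alpha(\mu}\big(\nabla_{\nu)}\phi^\alpha+2\phi_{\nu)}\phi^\alpha\big)-(B^\lambda B_\lambda h)_{\mu\nu}.
\]

In the interior, $\phi=d\log\ell$, and $\nabla\phi+2\phi\otimes\phi=-\ell^{-2}\eta$.
In a frame with $e_0=U$, we have $B_0=0$, and $\ell B_i$ is, up to sign, the generator of boosts in the $(e_0,e_i)$-plane.
Writing $\tr_3h=\sum_ih_{ii}$, we compute
\begin{gather*}
(\ell^2B^\lambda B_\lambda h)_{00}=6h_{00}+2\tr_3h,\qquad(\ell^2B^\lambda B_\lambda h)_{0i}=6h_{0i},\\
(\ell^2B^\lambda B_\lambda h)_{ij}=2h_{ij}+2h_{00}\delta_{ij}.
\end{gather*}
Since $\ell^2Vh=4\bar h-\ell^2B^\lambda B_\lambda h$, it follows that
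\[
(\ell^2Vh)_{00}=-4h_{00},\qquad(\ell^2Vh)_{0i}=-2h_{0i},\qquad(\ell^2Vh)_{ij}=2h_{ij}-2(\tr_3h)\delta_{ij}.
\]
These are the stated values.

\subsection{The Remaining Terms}

In \eqref{e.red}, the second derivatives of $h$ appear only through $-\frac12(\g^{-1})^{\alpha\beta}\nabla_\alpha\nabla_\beta h$.
Every term of \eqref{e.red} is a contraction of $\eta$, $\g$, $\g_b$, their inverses, $h$, and derivatives of $h$, $h_b$, and $\varphi$, with exactly two derivatives in total.
After multiplication by $\ell^2$, each $\nabla$ can be replaced by $Z$, at the cost of uniform coefficients.
In an orthonormal frame with $e_0=U$, all these contractions are bounded operations.

The value at $h=0$ gives $\mc S$.
Subtract it, the linear part at $M=0$, and the term $\ell^2H^{\alpha\beta}D_\alpha D_\beta h$.
What remains vanishes with $(h,Zh)$, is a polynomial of degree at most two in $Zh$, and has no linear part when $h_b$ vanishes to second order.
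By Taylor's formula, it has the form stated for $\mc N_h$.

Outside $\{-2\leq u\leq-1\}$, the metric $\g_b$ is Schwarzschild or flat, so $\mc S=0$.
Inside this set, $v\simeq e^{2T}$ and $w_2\simeq e^{\delta T}$, and its $\nu$-measure on $\Sigma_T$ is $O(e^{2T})$.
Thus \eqref{e.S} follows from \eqref{e.hb} and $\delta<1/2$.

\section{Proof of Lemma \ref{l.data}}\label{a.data}

Let $\rho(r)$ be the isotropic radius, defined by $R_M=\rho(1+M/2\rho)^2$.
Put
\[ \Phi(x)=x+\chi_0(-r)\big(\rho(r)-r\big)\frac xr,\qquad r=|x| . \]
Then $|\partial^j(\Phi(x)-x)|\lesssim_j|M|\langle x\rangle^{-j}\log(2+r)$.
So $\Phi$ is a diffeomorphism of $\R^3$, and pullback by $\Phi$ is bounded on the spaces $H^\sigma_\beta$.
For $r\geq2$, it pulls $(1+M/2|x|)^4e$ back to the metric $g_b$ that $\g_b$ induces on $\Sigma_0$.
For large $|x|$, the difference between $(1+M/2|x|)^4$ and $1+2M\langle x\rangle^{-1}$ is a symbol of order $-2$ and size $O(|M|)$.
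Since $\beta<2$, we conclude that
\[ \|\Phi^*g-g_b\|_{H^s_\beta}+\|\Phi^*K\|_{H^{s-1}_{\beta+1}}\lesssim\Gamma . \]

Let $N_b$ be the lapse of $\g_b$.
In Cartesian components on $\Sigma_0$, we prescribe
\[
h_{0\mu}=0,\qquad h_{ij}=(\Phi^*g-g_b)_{ij},\qquad\partial_th_{ij}=2N_b(\Phi^*K)_{ij}-\partial_t(\g_b)_{ij}.
\]
The last term is supported in $\{1\leq r\leq2\}$ and is $O(|M|)$ with all derivatives.
These choices induce the data $(\Phi^*g,\Phi^*K)$.

The four equations $\Upsilon=0$ are linear in $\partial_th_{0\mu}$, with an invertible coefficient matrix.
They determine $\ell\,\partial_th_{0\mu}$ as a sum of terms $a\,h$ and $a\,Zh$ that involve only the components already prescribed.
Since $H^s$ multiplies $H^{s-1}$, we get
\[ \|h\|_{H^s_\beta}+\|\partial_th\|_{H^{s-1}_{\beta+1}}\lesssim\Gamma . \]
On $\Sigma_0$, we have $U=\partial_t$, $\ell\simeq\langle x\rangle$, and $w_2\simeq\langle x\rangle^{\beta}$, and each ball $Q$ has Euclidean radius comparable to $\langle x\rangle$.
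The left-hand side is therefore comparable to $[h(0)]_s$.

\end{document}
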